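\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bifurcation and multiplicity without symmetry:\\
superlinear elliptic problems with exactly\\ three nontrivial solutions
\thanks{2020 {\it Mathematics Subject Classification.} Primary: 35J61;
Secondary: 35B32, 35B45, 58E05.
{\it Key words and phrases.} Superlinear Dirichlet problem, number of solutions,
jumping nonlinearity, bifurcation.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
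A superlinear, subcritical Dirichlet problem $-\Delta u=f(x,u)$ has at least three
nontrivial solutions. It has infinitely many if $f$ is odd in $u$ or if the domain is an
interval. Whether it always has infinitely many is an old question of critical point theory.
We answer it in the negative. On every smooth bounded domain of dimension $n\ge2$, and for
every $p>1$ close to $1$, we construct a smooth $f$ of exact growth $|u|^p$ which satisfies
the Ambrosetti--Rabinowitz and Nehari conditions, and for which there are exactly three
nontrivial solutions.
\end{abstract}

\tableofcontents

\section{Introduction}

For a large class of quasi-linear variational problems, Lu \cite[Theorems 3.3, 3.5]{Lu} proved
that the eigenvalues of the linearization are bifurcation points. For even functionals he
obtained many more solutions \cite[Theorems 3.1, 3.7]{Lu}. This leaves the question of how
much multiplicity survives, away from the trivial branch, when evenness is dropped. The test
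case is
\begin{equation}\label{e:intro}
-\Delta u=\lambda u+f(x,u)\quad\hbox{in }\Omega\subset\R^n,\qquad
u=0\quad\hbox{on }\partial\Omega,
\end{equation}
with $f$ superlinear and subcritical. There are infinitely many bifurcation points. If $n=1$,
the branches are kept apart by the number of zeros \cite{Rab71}, and there are infinitely many
solutions at $\lambda=0$ \cite{Ne,St1}. There are also infinitely many in every dimension if
$f$ is odd \cite{AR}. It has long been asked whether this remains true for $n\ge2$ without
symmetry; see \cite{Rab86,BWW} for accounts of the problem. The known general lower bound is
three nontrivial solutions \cite{Wa,CCN,BW}.

We prove that this bound is attained on every smooth bounded domain of dimension $n\ge 2$
(Theorem~\ref{th:main}). Moreover, our nonlinearity admits an a priori bound for all solutions,
including those which change sign, and the bound survives every perturbation of lower order.

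The idea is as follows. On functions of a given height our $f$ is close to a jumping
nonlinearity $a(x)u^+-b(x)u^-$, whose coefficients increase slowly with the height. Solutions
can occur only near heights at which this homogeneous problem is resonant, that is, has a
nonzero solution. We find an increasing, unbounded path $(a,b)$ with only three resonances.
The coefficients are sums of small potential wells. A deep well in $a$ forces a solution to be
almost nonpositive around the well, and a deep well in $b$ forces it to be almost nonnegative.
Since points have zero capacity for $n\ge2$, neither well is felt as a source. Completed wells
therefore overdetermine the equation, and this prevents resonance while the next wells are
being added.

Section~\ref{sec:pre} fixes the hypotheses and lists the known results that we use.
Section~\ref{sec:main} states the main theorem and derives it from the existence of the path.
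The path is constructed in Section~\ref{sec:path}. Section~\ref{sec:bif} gives the
consequences for (\ref{e:intro}) and for forced problems. Two elementary lemmas on wells are
proved in Appendix~\ref{app}.

Our construction needs a growth exponent close to $1$, and the dependence of $f$ on $x$ becomes
finer as $|u|$ grows. It does not decide the autonomous case $f=f(u)$ on a general domain, nor
the case $f=|u|^{p-1}u+h(x)$ beyond the range of \cite{BL}.

\section{Hypotheses and preliminaries}\label{sec:pre}

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is a bounded connected open set with $C^\infty$
boundary. We write $u^\pm=\max\{\pm u,0\}$ and $F(x,u)=\int_0^uf(x,s)\,ds$, and consider
\begin{equation}\label{e:P}
-\Delta u=f(x,u)\quad\hbox{in }\Omega,\qquad u=0\quad\hbox{on }\partial\Omega .
\end{equation}

\noindent\textsf{Hypothesis} $\mathfrak S_p$.\quad
The exponent satisfies $p>1$ and $(n-2)p<n+2$, the function $f$ belongs to
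$C^\infty(\overline\Omega\times\R)$, and there are constants $c,C,T>0$ and $\mu>2$ such that
for all $x\in\overline\Omega$:
\begin{enumerate}
\item[(i)] $f(x,0)=f_u(x,0)=0$;
\item[(ii)] $c|u|^{p+1}\le uf(x,u)\le C|u|^{p+1}$ and $|f_u(x,u)|\le C|u|^{p-1}$ for $|u|\ge1$;
\item[(iii)] $f_u(x,u)>f(x,u)/u>0$ for $u\ne0$ (the Nehari condition);
\item[(iv)] $uf(x,u)\ge\mu F(x,u)$ for $|u|\ge T$ (the Ambrosetti--Rabinowitz condition).
\end{enumerate}

Under this hypothesis the weak solutions of (\ref{e:P}) in $H^1_0(\Omega)$ are smooth on
$\overline\Omega$. The Lagrangian $\frac12|\nabla u|^2-F(x,u)$ belongs to the class studied in
\cite[Section 3]{Lu}, with $m=N=1$.

\begin{theorem}[\cite{AR,BW}; see also \cite{Wa,CCN}]\label{th:known}
Under Hypothesis $\mathfrak S_p$, problem (\ref{e:P}) has a positive solution, a negative
solution and a solution which changes sign.
\end{theorem}

Fix $q>n$ and put $X=W^{2,q}(\Omega)\cap W^{1,q}_0(\Omega)$. This space embeds compactly in
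$C^1(\overline\Omega)$. Its elements are extended by zero to $\R^n$. For bounded functions
$a,b\ge0$ we write
$$
\cL_{a,b}u=-\Delta u-au^++bu^- .
$$
Besides the usual $W^{2,q}$ and Schauder estimates \cite{GT}, we use three standard facts.
\begin{enumerate}
\item[(E1)] If $u\in X$ satisfies $|\Delta u|\le M|u|+N$ in $\Omega\cap B(x,2R)$, and
$MR^2\le M_0$, then
$$
\sup_{B(x,R)}|u|\le C(n,M_0)\Big(R^{-n}\int_{B(x,2R)}|u|+R^2N\Big).
$$
This is the local maximum principle \cite[Chapters 8, 9]{GT} for the subsolution $|u|$.
\item[(E2)] If $u\in W^{2,2}_{\rm loc}$ satisfies $|\Delta u|\le M|u|$ in a connected open set
and vanishes on a nonempty open subset, then $u=0$ \cite[Theorem 17.2.6]{Ho}.
\item[(E3)] A bounded harmonic function $u\not\equiv0$ outside a ball satisfies
$u(y)=|y|^{-\nu}\big(Y(y/|y|)+o(1)\big)$ as $|y|\to\infty$, where $\nu\ge0$ and $Y$ is a nonzero
spherical harmonic, possibly constant. This is the first nonzero term of its Laurent series
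\cite[Chapter 10]{ABR}.
\end{enumerate}

\section{Superlinear problems with exactly three nontrivial solutions}\label{sec:main}

Here is our main result.

\begin{theorem}\label{th:main}
There is $p_0=p_0(\Omega)>1$ such that for every $p\in(1,p_0)$ some $f$ satisfying
Hypothesis $\mathfrak S_p$ has the following properties.
\begin{enumerate}
\item[\rm (I)] Problem (\ref{e:P}) has exactly three nontrivial solutions. One is positive, one
is negative and one changes sign. All three are nondegenerate.
\item[\rm (II)] There is $\varepsilon>0$ such that for every $A>0$ the set
$$
\{u\in X:\ |\Delta u+f(x,u)|\le\varepsilon|u|^p+A\ \hbox{ a.e. in }\Omega\}
$$
is bounded in $L^\infty(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
{\bf (a)} Thus Theorem~\ref{th:known} is optimal on every $\Omega$, including the ball, where
radially symmetric problems have infinitely many solutions \cite{St3}. We know of no earlier
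example satisfying Hypothesis $\mathfrak S_p$ whose solution set is finite, or even bounded.

{\bf (b)} The perturbation theory of \cite{BB,St2,Rab82,BL} gives infinitely many solutions when
$f$ differs from an odd function by terms of sufficiently low order. For instance,
$f=|u|^{p-1}u+h(x)$ is covered if $(n-2)p<n$ \cite{BL}. By (II), a restriction on the departure
from oddness is needed even for $p$ close to $1$.

{\bf (c)} The closest negative result that we know is Dancer's counterexample \cite{Da89} to
the Lazer--McKenna conjecture. It concerns asymptotically linear problems, in which only
finitely many eigenvalues are crossed.
\end{remark}

The theorem rests on the next proposition, which is proved in Section~\ref{sec:path}. In the
language of jumping nonlinearities \cite{Fu,Da77}, it gives an increasing path of weights
which meets the Dancer--Fu\v c\'{\i}k spectrum at most three times.

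\begin{proposition}\label{prop:path}
There exist $a,b\in C^\infty(\overline\Omega\times[0,\infty))$, disjoint closed balls
$B_+,B_-\subset\Omega$, smooth functions $m_\pm\ge0$ supported in $B_\pm$, and $C_0\ge1$ such
that the following holds with $\cL_t=\cL_{a(\cdot,t),b(\cdot,t)}$.
\begin{enumerate}
\item[\rm (i)] $0\le\partial_ta\le C_0$ and $0\le\partial_tb\le C_0$. For $0\le t\le3/2$ we
have $a(\cdot,t)=tm_+$ and $b(\cdot,t)=tm_-$.
\item[\rm (ii)] $t\|u\|_\infty\le C_0\|\cL_tu\|_\infty$ for all $t\ge3/2$ and $u\in X$.
\item[\rm (iii)] At most three pairs $(t,v)\in[0,3/2]\times X$ satisfy $\cL_tv=0$ and
$\|v\|_\infty=1$. For each of them $t>0$, the function $v$ has no zero in $B_+\cup B_-$, and $v$
spans the kernel of $-\Delta-tm_v$ in $X$, where
$$
m_v=m_+{\bf 1}_{\{v>0\}}+m_-{\bf 1}_{\{v<0\}} .
$$
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
{\bf Step 1} ({\it Definition of $f$}).
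Let $\theta=p-1\in(0,1)$ be so small that $p$ is subcritical. Fix an even function
$\eta\in C^\infty(\R)$ which vanishes to infinite order at $0$, satisfies $0<\eta\le1$ elsewhere,
and equals $1$ outside $(-1,1)$. Put
$$
\tau(u)=\exp\Big(\theta\int_0^{|u|}\frac{\eta(s)}s\,ds\Big)-1 .
$$
This function is smooth and even, and vanishes to infinite order at $0$. It satisfies
\begin{equation}\label{e:tau}
u\tau'(u)=\theta\eta(u)(1+\tau(u)),
\end{equation}
and $1+\tau(u)=(1+\tau(1))|u|^\theta$ for $|u|\ge1$. For $0<|y|\le|z|$ it follows that
\begin{equation}\label{e:log}
0\le\tau(z)-\tau(y)\le\theta(1+\tau(z))\log\frac{|z|}{|y|},\qquad
\tau(z)-\tau(y)\ge\theta\log\frac{|z|}{|y|}\quad\hbox{if }|y|\ge1 .
\end{equation}
Define
\begin{equation}\label{e:f}
f(x,u)=a(x,\tau(u))\,u^+-b(x,\tau(u))\,u^-+\theta\tau(u)\,u .
\end{equation}
Near $u=0$ this equals $\tau(u)(m_+u^+-m_-u^-+\theta u)$. Hence $f$ is smooth and satisfies (i)
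of Hypothesis $\mathfrak S_p$. By Proposition~\ref{prop:path}(i), the quotient $Q=f/u$ satisfies
$$
\theta\tau\le Q\le(C_0+1)\tau,\qquad
\theta\,u\tau'\le uQ_u\le(C_0+1)\,u\tau'\qquad(u\ne0).
$$
Since $f_u=Q+uQ_u$, conditions (ii) and (iii) follow. For $|u|\ge1$, (\ref{e:tau}) gives
$uQ_u\ge2\delta Q$ with $2\delta=\theta^2/(C_0+1)$. Therefore $uf-(2+2\delta)F$ is nondecreasing
in $|u|$ on each of the half-lines $\pm u\ge1$, and so it is bounded below. As $F\to\infty$
uniformly when $|u|\to\infty$, condition (iv) holds with $\mu=2+\delta$.

\medskip\noindent
{\bf Step 2} ({\it The a priori bound}).
Let $0\ne u\in X$, $R=\|u\|_\infty$ and $t=\tau(R)$. We have $|y|\log(R/|y|)\le R$ for
$0<|y|\le R$. Hence (\ref{e:log}) and Proposition~\ref{prop:path}(i) give
\begin{equation}\label{e:freeze}
\|f(\cdot,u)-a(\cdot,t)u^++b(\cdot,t)u^-\|_\infty\le2C_0\theta(1+t)R .
\end{equation}
Assume from now on that $\theta\le1/(8C_0^2)$. If $t\ge3/2$, then
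Proposition~\ref{prop:path}(ii) yields $tR\le\frac12tR+C_0\|\Delta u+f(\cdot,u)\|_\infty$.
That is,
$$
\tau(R)R\le2C_0\|\Delta u+f(\cdot,u)\|_\infty\qquad\hbox{whenever }\tau(R)\ge3/2 .
$$
Since $\tau(R)R\ge R^p$ for large $R$, this proves (II) with $\varepsilon=1/(4C_0)$. It also
shows that every solution of (\ref{e:P}) satisfies $\tau(\|u\|_\infty)<3/2$.

\medskip\noindent
{\bf Step 3} ({\it Limits of solutions as $\theta\to0$}).
In the remaining steps $\theta$ runs through a sequence tending to $0$. We omit the index, pass
to subsequences freely, and denote by $c,C$ positive constants independent of $\theta$.

Let $u$ be a nontrivial solution for each $\theta$, and let $R=\|u\|_\infty$. We may assume that
$\tau(R)\to t\in[0,3/2]$. By (\ref{e:freeze}), $u/R$ is bounded in $X$, and it converges in
$C^1(\overline\Omega)$ to some $v\in X$ with $\cL_tv=0$ and $\|v\|_\infty=1$. So $(t,v)$ is one
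of the pairs in Proposition~\ref{prop:path}(iii). Since $t>0$, while $\tau\to0$ on bounded sets,
we have $R\to\infty$. Put $B=B_+\cup B_-$. For small $\theta$, the function $u$ has the sign of
$v$ on $B$, and $|u|\ge cR$ there. Consequently
\begin{equation}\label{e:reduced}
-\Delta u=(m_v+\theta)\,\tau(u)\,u\quad\hbox{in }\Omega .
\end{equation}
By (\ref{e:log}), $\tau(u)\to t$ uniformly on $B$. Note also that $m_v\not\equiv0$, because
$v\neq0$.

\medskip\noindent
{\bf Step 4} ({\it At most three nontrivial solutions}).
We use the usual uniqueness argument for exponents close to $1$; cf.\ \cite{Lin}. Suppose that
there are four nontrivial solutions along a sequence $\theta\to0$. Then two of them,
$u\ne\tilde u$, have the same limit pair $(t,v)$. Let their norms be $R\ge\tilde R$.
From (\ref{e:reduced}) and Green's formula,
$$
I:=\int_\Omega m_v\,u\tilde u\,(\tau(u)-\tau(\tilde u))
=-\theta\int_\Omega u\tilde u\,(\tau(u)-\tau(\tilde u)).
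$$
By (\ref{e:log}) this implies
\begin{equation}\label{e:I}
|I|\le\frac52\,\theta^2\int_\Omega|u\tilde u|\,\big|\log|u/\tilde u|\big| ,
\end{equation}
where the integrand is read as $0$ if $u\tilde u=0$.

First, $\Lambda=\log(R/\tilde R)$ stays bounded. Otherwise we may assume $\Lambda\to\infty$. On
$B$ we have $u\tilde u\ge cR\tilde R$ and $\log|u/\tilde u|\ge\Lambda-C$, so (\ref{e:log}) gives
$I\ge c\theta R\tilde R\Lambda$. But (\ref{e:I}) gives $|I|\le C\theta^2R\tilde R(\Lambda+1)$, a
contradiction.

Next put $d=\|u-\tilde u\|_\infty$ and $w=(u-\tilde u)/d$. Then
$$
-\Delta w=Vw,\qquad V=\int_0^1f_u(x,\tilde u+s(u-\tilde u))\,ds .
$$
Outside $B$ we have $V=O(\theta)$. At a point of $B$, every value $y$ between $u$ and $\tilde u$
has the sign of $v$, and $\tau(y)\to t$ and $y\tau'(y)\to0$ uniformly. Thus $V\to tm_v$
uniformly in $\Omega$. By Proposition~\ref{prop:path}(iii), $w$ converges uniformly to $v$ or to
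$-v$. It follows that $|u|-|\tilde u|$ has one sign on all of $B$, and that its modulus there is
at least $cd$. Hence (\ref{e:log}) gives
$$
|I|\ge c\,R\tilde R\cdot\theta d/R=c\,\theta\tilde Rd .
$$
On the other hand, $yz\log(z/y)\le z(z-y)$ for $0<y\le z$, so (\ref{e:I}) gives
$|I|\le C\theta^2Rd$. Since $R/\tilde R$ is bounded, this is impossible for small $\theta$.

Together with Theorem~\ref{th:known}, this proves the first two assertions of (I) for all small
$\theta$.

\medskip\noindent
{\bf Step 5} ({\it Nondegeneracy}).
Suppose that along a sequence $\theta\to0$ there are nontrivial solutions $u$ and functions
$w\in X$ with $-\Delta w=f_u(x,u)w$ and $\|w\|_\infty=1$. As in Step 4, $w\to\pm v$ uniformly.
Green's formula and (\ref{e:tau}) give
$$
0=\frac1{\theta R}\int_\Omega\big(f_u(x,u)u-f(x,u)\big)w
=\int_\Omega(m_v+\theta)\,\eta(u)(1+\tau(u))\,\frac uR\,w .
$$
The right side tends to $\pm(1+t)\int_\Omega m_vv^2\ne0$. This contradiction completes the
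proof.
\end{proof}

\section{Jumping nonlinearities without resonance}\label{sec:path}

Fix a radial function $\varrho\in C_c^\infty(B(0,1))$ with $\varrho\ge0$ and $\int\varrho=1$. For
$z\in\R^n$ and $0<s<R$ put
$$
\varrho_{z,s}(x)=s^{-n}\varrho\Big(\frac{x-z}s\Big),\qquad
\gamma(s,R)=\frac1{|S^{n-1}|}\int_s^R\sigma^{1-n}\,d\sigma,\qquad
W_{z,s}=\frac{2\varrho_{z,s}}{\gamma(s,2s)} .
$$
We call $W_{z,s}$ the {\it well} of centre $z$ and radius $s$. Since
$\gamma(s,2s)=\gamma(1,2)s^{2-n}$, we have
\begin{equation}\label{e:scale}
W_{z,s}(x)=s^{-2}\,W_{0,1}\big((x-z)/s\big).
\end{equation}
Since $n\ge2$, we also have
\begin{equation}\label{e:cap}
\gamma(s,R)\to\infty\quad\hbox{as }s\to0,\ \hbox{for fixed }R .
\end{equation}

We need two lemmas, which are proved in Appendix~\ref{app}. Both use the test function argument
familiar from problems of Ambrosetti--Prodi type \cite{AP,KW}. The first gives at the same time a
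sign condition on $u$ and a bound on the source produced by a well.

\begin{lemma}\label{lem:one}
Let $B=B(z,R)$, $0<2s\le R$, $0\le V\le M$ and $MR^2\le n$. If $u\in W^{2,q}(B)$ satisfies
$-\Delta u=W_{z,s}u^++Vu+g$ in $B$, then
$$
\frac1{|\partial B|}\int_{\partial B}u+\frac{\gamma(s,R)}2\int_BW_{z,s}u^+
\le\frac{R^2}n\Big(M\max_{\partial B}|u|+\|g\|_\infty\Big).
$$
\end{lemma}

\begin{lemma}\label{lem:two}
Let $z_+\ne z_-$ be points of $\Omega$, and let $s_+,s_->0$ be sufficiently small. Put
$B_\pm=\overline{B(z_\pm,s_\pm)}$ and $W_\pm=W_{z_\pm,s_\pm}$. There are smooth functions
$0\le m_\pm\le W_\pm/2$ with the following properties.
\begin{enumerate}
\item[\rm (i)] If $\alpha>1$, $\alpha m_+\le a\le W_+$ and $\alpha m_-\le b\le W_-$, then
$\cL_{a,b}u=0$ has only the zero solution in $X$.
\item[\rm (ii)] Assertion (iii) of Proposition~\ref{prop:path} holds for
$\cL_t=\cL_{tm_+,tm_-}$.
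\end{enumerate}
\end{lemma}

We place the wells at centres of dyadic cubes. For an integer $j\ge0$, the centres of
{\it level} $j$ form the finite set
$$
Z_j=\Big\{z\in\Omega\cap2^{-j}\big(\Z^n+(\tfrac12,\dots,\tfrac12)\big):\
\dist(z,\partial\Omega)\ge2^{-j}\Big\}.
$$
Since $Z_i\subset2^{-j}\Z^n$ for $i<j$, these sets are disjoint, and
\begin{equation}\label{e:sep}
|z-z'|\ge2^{-j-1}\qquad\hbox{for } z\in Z_j,\ z'\in Z_i,\ i\le j,\ z\ne z' .
\end{equation}
Let $L\ge4$ be an integer, and put $W_z=W_{z,2^{-j}/L}$ for $z\in Z_j$. Wells of the same level
have disjoint supports. Wells of even level are called {\it positive}, and those of odd level
{\it negative}.

A {\it configuration of order $j$} is a family of numbers $\kappa_z\in[0,1]$,
$z\in Z_0\cup\dots\cup Z_j$, such that any two distinct centres with $0<\kappa_z<1$ are at
distance at least $L2^{-j}$. Its coefficients are
$$
a=\sum_{z\ {\rm positive}}\kappa_zW_z,\qquad b=\sum_{z\ {\rm negative}}\kappa_zW_z .
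$$
We measure functions in the norm
$$
|u|_j=\sup_{x\in\R^n}\,2^{jn}\int_{B(x,2^{-j})}|u| .
$$

\begin{proposition}\label{prop:key}
Consider, for configurations of order $j$, the estimate
\begin{equation}\label{e:key}
|u|_j\le K\,4^{-j}\,\|\cL_{a,b}u\|_\infty\qquad\forall u\in X .
\end{equation}
\begin{enumerate}
\item[\rm (A)] There is $K$ such that (\ref{e:key}) holds whenever $j\ge K$, $L\ge K$ and
$\kappa_z=1$ for all $z\in Z_{j-1}\cup Z_{j-2}$.
\item[\rm (B)] Fix $j$, a positive centre $z_+$ and a negative centre $z_-$, both of level at
most $j$. There is $K$ such that (\ref{e:key}) holds whenever $L\ge K$ and
$\kappa_{z_+}=\kappa_{z_-}=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by blow-up, in the manner of \cite{GS}. Steps 1--4 are common to (A) and (B), and we
pass to subsequences freely.

\medskip\noindent
{\bf Step 1} ({\it Rescaling}).
If the assertion fails, there are $L_k\to\infty$, configurations of order $j_k$ with
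coefficients $a_k,b_k$, and $u_k\in X$ such that
$$
|u_k|_{j_k}=1,\qquad 4^{-j_k}\|\cL_{a_k,b_k}u_k\|_\infty\to0 .
$$
Here $j_k\to\infty$ in case (A), and $j_k=j$ in case (B). Choose a point $x_k$ at which the
quantity defining $|u_k|_{j_k}$ is at least $1/2$. Pass to the variable $y=2^{j_k}(x-x_k)$,
multiply the coefficients by $4^{-j_k}$, and keep the old names. On the rescaled domain
$\Omega_k$ we obtain
\begin{equation}\label{e:resc}
-\Delta u_k=a_ku_k^+-b_ku_k^-+g_k,\qquad\|g_k\|_\infty\to0,
\end{equation}
\begin{equation}\label{e:norm}
\int_{B(0,1)}|u_k|\ge\frac12,\qquad\int_{B(y,1)}|u_k|\le1\quad\forall y\in\R^n .
\end{equation}
The domains $\Omega_k$ meet $B(0,1)$, and they converge locally, together with their
boundaries, to a domain $H$. In case (A), $H$ is $\R^n$ or a half-space. In case (B), it is a
translate of $2^j\Omega$.

By (\ref{e:scale}), a well of level $i$ becomes a well of radius $2^{j_k-i}/L_k$. We discard
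the wells with $\kappa_z=0$. The remaining ones have the following properties.
\begin{enumerate}
\item[(a)] Their centres are at mutual distance at least $1/2$. Their supports are at distance
at least $1/2$ from $\R^n\setminus\Omega_k$.
\item[(b)] The centres of two distinct wells of radii $s\le s'$ are at distance at least
$L_ks/2$.
\item[(c)] Distinct centres with $\kappa_z<1$ are at distance at least $L_k$.
\item[(d)] For every $T>0$, the sum of all wells of radius at least $T$ is at most $CT^{-2}$.
\end{enumerate}
Indeed, (a)--(c) follow from (\ref{e:sep}) and the definitions, and (d) follows by summing
(\ref{e:scale}) over the levels.

\medskip\noindent
{\bf Step 2} ({\it Limits of the wells}).
By (a) and a diagonal argument, the sets of centres converge locally to a $1/2$-separated set
$S\subset H$. Each $z\in S$ is the limit of a sequence of centres $z_k$, unique for large $k$.
We may assume that the sign of the well at $z_k$ is eventually constant, and that its radius
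$s_k(z)$ tends to some $s(z)\in[0,\infty]$. We may also assume that either $\kappa_{z_k}=1$ for
all large $k$, in which case we call $z$ {\it complete}, or $\kappa_{z_k}<1$ for all large $k$.

By (c), at most one point of $S$ is incomplete. Let $S_*$ be the set of incomplete points. By
(b), at most one point of $S$ has $s(z)>0$. If there is such a point and $s(z)<\infty$, put
$E=\overline{B(z,s(z))}$. Otherwise put $E=\emptyset$. Thus $E\cup S_*$ is a compact subset of
$H$. Let $S_0=\{z\in S:s(z)=0\}$.

Let $D$ be any ball. For fixed $T$, the wells of radius less than $T$ which meet $D$ have their
centres in a bounded set. For large $k$ they therefore correspond to points of $S$. The other
wells are controlled by (d). Hence for large $k$, equation (\ref{e:resc}) takes in
$D\cap\Omega_k$ the form
\begin{equation}\label{e:local}
-\Delta u_k=\sum_{z\in S_0\cap\overline D}\pm\,\kappa_{z_k}W_{z_k,s_k(z)}\,u_k^\pm+V_ku_k+g_k,
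\qquad 0\le V_k\le M .
\end{equation}
Here each sign is that of the well, and $M$ is independent of $k$ and $D$. Since $T$ is
arbitrary, $V_k\to0$ uniformly on compact subsets of $D\setminus E$.

\medskip\noindent
{\bf Step 3} ({\it Convergence of $u_k$}).
By (E1), (\ref{e:norm}) and (\ref{e:local}), the $u_k$ are locally uniformly bounded on
$\R^n\setminus S_0$. By interior estimates they converge in $C^1_{\rm loc}(H\setminus S_0)$ to a
function $u$, which we extend by zero outside $H$. By (a), $-\Delta u_k=g_k$ within distance
$1/2$ of $\partial\Omega_k$. The domains $\Omega_k$ satisfy a uniform exterior ball condition,
so the usual barrier gives $|u_k|\le C\dist(\cdot,\partial\Omega_k)$ within distance $1/8$ of
$\partial\Omega_k$. Hence $u$ vanishes continuously on $\partial H$.

Let $z\in S_0$. In $B(z,1/4)$ the sum in (\ref{e:local}) has only one term, and this term has a
fixed sign. Test (\ref{e:local}) with a cut-off function equal to $1$ near $z$. By
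(\ref{e:norm}), the term is bounded in $L^1$. So $u_k$ and $\Delta u_k$ are bounded in
$L^1(B(z,1/4))$, and $(u_k)$ is relatively compact in $L^1(B(z,1/8))$.

Altogether $u_k\to u$ in $L^1_{\rm loc}(\R^n)$. Thus $u$ satisfies (\ref{e:norm}), and in
particular $u\not\equiv0$. Moreover,
\begin{equation}\label{e:limit}
-\Delta u=Vu+\sum_{z\in S_0}q_z\delta_z\quad\hbox{in }H
\end{equation}
in the sense of distributions, where $q_z\in\R$, $0\le V\le M$, and $V=0$ outside $E$.

\medskip\noindent
{\bf Step 4} ({\it Complete wells impose a sign and carry no source}).
Let $z\in S_0$ be complete and positive. Fix $R<1/4$ with $MR^2\le n$, and apply
Lemma~\ref{lem:one} to $u_k$ in $B(z_k,R)$. The boundary terms converge, while
$\gamma(s_k(z),R)\to\infty$ by (\ref{e:cap}). Hence $q_z=0$ and
$$
\frac1{|\partial B(z,R)|}\int_{\partial B(z,R)}u\le\frac{MR^2}n\max_{\partial B(z,R)}|u| .
$$
Since $q_z=0$, elliptic regularity in (\ref{e:limit}) shows that $u$ is of class $W^{2,q}$ near
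$z$, and so continuous. Letting $R\to0$ gives $u(z)\le0$. For a negative well we apply the same
argument to $-u_k$. Thus, for every complete $z\in S_0$,
\begin{equation}\label{e:signs}
q_z=0,\qquad u(z)\le0\ \hbox{ if $z$ is positive},\qquad u(z)\ge0\ \hbox{ if $z$ is negative}.
\end{equation}
In particular, $u\in W^{2,q}_{\rm loc}(H\setminus S_*)$ satisfies $|\Delta u|\le M|u|$ there,
and $u$ is harmonic in $H\setminus(E\cup S_*)$.

\medskip\noindent
{\bf Step 5} ({\it Contradiction in case (B)}).
All radii tend to $0$, so $E=\emptyset$. Since $u\not\equiv0$, there is an incomplete point
$z_*$, and $u$ is a nonzero multiple of the Green function of $H$ with pole $z_*$. So $u$ has a
strict sign in $H\setminus\{z_*\}$. This contradicts (\ref{e:signs}) at the limit of $z_+$ or at
the limit of $z_-$.

\medskip\noindent
{\bf Step 6} ({\it Contradiction in case (A)}).
The rescaled lattices of levels $j_k-1$ and $j_k-2$ converge to translates of $2\Z^n$ and
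$4\Z^n$. The points of these two lattices which lie in $H$, at distance greater than $4$ from
$\partial H$, are complete points of $S_0$. They are positive for one lattice and negative for
the other.

If $H$ is a half-space, move the origin to $\partial H$ and extend $u|_H$ by odd reflection. In
either case we obtain a harmonic function outside a ball, and it is bounded by (\ref{e:norm}).
Suppose that it does not vanish identically, and let $Y$ be as in (E3). As $Y$ is analytic, it
has a strict sign on some closed spherical cap contained in $H$. Then $u$ has a strict sign on
the distant part of the cone over this cap. That part contains arbitrarily large balls, and
therefore complete points of $S_0$ of both signs. This contradicts (\ref{e:signs}).

Hence $u$ vanishes outside a ball. The set $H\setminus S_*$ is connected, because $n\ge2$ and
$S_*$ has at most one point. Now (E2) gives $u\equiv0$, contrary to Step 3.
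\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
{\bf Step 1} ({\it Choice of the constants}).
Take an even integer $j_0$, larger than the constant of Proposition~\ref{prop:key}(A), such
that $Z_{j_0}$ and $Z_{j_0+1}$ are nonempty. Pick $z_+\in Z_{j_0}$ and $z_-\in Z_{j_0+1}$. Then
fix $L$ so large that Proposition~\ref{prop:key}(A) applies, that
Proposition~\ref{prop:key}(B) applies with $j=j_0+1$, and that Lemma~\ref{lem:two} applies to
the wells $W_\pm=W_{z_\pm}$. That lemma provides $B_\pm$ and $m_\pm$. From now on constants may
depend on $j_0$ and $L$.

\medskip\noindent
{\bf Step 2} ({\it Definition of the path}).
Let $\alpha:[0,2]\to[0,2]$ be smooth and nondecreasing, with $\alpha(t)=t$ for $t\le3/2$ and
$\alpha=2$ near $t=2$. To {\it raise} a coefficient during an interval will mean to interpolate
between its two values by a fixed smooth nondecreasing function, constant near the end points,
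rescaled to that interval.
\begin{itemize}
\item On $[0,2]$ put $(a,b)=\alpha(t)(m_+,m_-)$.
\item On $[2,3]$ raise $(a,b)$ from $(2m_+,2m_-)$ to $(W_+,W_-)$.
\item On $[3,4]$ raise $\kappa_z$ from $0$ to $1$ for the other centres
$z\in Z_{j_0}\cup Z_{j_0+1}$, one after another.
\item For $i\ge1$ put $j=j_0+1+i$, and split $Z_j$ into its $L^n$ classes modulo $L2^{-j}\Z^n$,
some of which may be empty. Split $[4^i,4^{i+1}]$ into $L^n$ equal intervals, one for each
class. During each interval raise $\kappa_z$ from $0$ to $1$ for all $z$ in its class.
\end{itemize}
The functions $a,b$ are smooth and nondecreasing in $t$. The wells raised during
$[4^i,4^{i+1}]$ have disjoint supports and height at most $C4^i$, and each is raised during an
interval of length $3\cdot4^iL^{-n}$. So $\partial_ta$ and $\partial_tb$ are bounded, and (i)
holds.

\medskip\noindent
{\bf Step 3} ({\it Proof of (ii) and (iii)}).
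By Lemma~\ref{lem:two}(i), the equation $\cL_tu=0$ has only the zero solution for $1<t\le3$.
With Lemma~\ref{lem:two}(ii) this gives (iii). It also gives (ii) for $3/2\le t\le3$. Indeed,
a sequence with $t_k\in[3/2,3]$, $\|u_k\|_\infty=1$ and $\|\cL_{t_k}u_k\|_\infty\to0$ would be
bounded in $X$, and a subsequence would converge to a nonzero solution.

For $t\ge3$, the pair $(a,b)$ comes from a configuration of some order $j$ with $t\le4^j$.
Estimate (\ref{e:key}) holds for it, by Proposition~\ref{prop:key}(B) if $t\le4$ and by
Proposition~\ref{prop:key}(A) if $t\ge4$. Since $a+b\le C4^j$, (E1) now gives
$$
\|u\|_\infty\le C\big(|u|_j+4^{-j}\|\cL_tu\|_\infty\big)\le C4^{-j}\|\cL_tu\|_\infty
\le\frac Ct\,\|\cL_tu\|_\infty ,
$$
with $C$ independent of $t$. This is (ii).
\end{proof}

\section{Bifurcations for superlinear problems without symmetry}\label{sec:bif}

Fix $\sigma\in(0,1)$. For $\lambda\in\R$ and $h\in C^\sigma(\overline\Omega)$ consider
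\begin{equation}\label{e:forced}
-\Delta u=\lambda u+f(x,u)+h(x)\quad\hbox{in }\Omega,\qquad
u=0\quad\hbox{on }\partial\Omega .
\end{equation}

\begin{theorem}\label{th:bif}
Let $f$ be as in Theorem~\ref{th:main}.
\begin{enumerate}
\item[\rm (i)] If $|\lambda|+\|h\|_\infty$ stays bounded, the solutions of (\ref{e:forced}) stay
bounded in $X$. In particular, there is no bifurcation from infinity at any $\lambda\in\R$.
\item[\rm (ii)] If $|\lambda|+\|h\|_\infty$ is small, (\ref{e:forced}) has exactly four
solutions.
\item[\rm (iii)] For each $\lambda$, problem (\ref{e:forced}) has only finitely many solutions
for all $h$ in an open dense subset of $C^\sigma(\overline\Omega)$.
\item[\rm (iv)] Let $h=0$. Every Dirichlet eigenvalue of $-\Delta$ is a bifurcation point, but
at most three connected components of the closure of the set of nontrivial solutions meet
$\{\lambda=0\}$.
\end{enumerate}
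\end{theorem}

\begin{proof}
Assertion (i) follows from Theorem~\ref{th:main}(II), because
$|\lambda u+h|\le\varepsilon|u|^p+A$ for a suitable $A$.

By (i) and compactness, every solution is close to a solution of (\ref{e:P}) when
$|\lambda|+\|h\|_\infty$ is small. The four solutions of (\ref{e:P}), including $0$, are
nondegenerate. So (ii) follows from the implicit function theorem.

By (i) and the Schauder estimates, $u\mapsto-\Delta u-\lambda u-f(\cdot,u)$ is a proper smooth
Fredholm map of index zero from
$\{u\in C^{2,\sigma}(\overline\Omega):u|_{\partial\Omega}=0\}$ to $C^\sigma(\overline\Omega)$.
Its regular values form an open dense set by the Sard--Smale theorem \cite{Sm}, which needs no
separability for proper maps. Their preimages are finite. This proves (iii).

The first part of (iv) is the bifurcation theorem for potential operators \cite{Rab77},
\cite[Theorem 3.5]{Lu}. The second follows from Theorem~\ref{th:main}(I), since $\lambda=0$ is
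not a bifurcation point.
\end{proof}

\begin{remark}
For the odd nonlinearity $f=|u|^{p-1}u$, with $p$ subcritical and $\lambda=0$, Bahri \cite{Ba}
proved that (\ref{e:forced}) has infinitely many solutions for a residual set of
$h\in H^{-1}(\Omega)$. By (ii) and (iii), a nonlinearity with the same growth and monotonicity
can behave in the opposite way.
\end{remark}

\appendix
\section{Appendix:\quad Proofs of Lemmas~\ref{lem:one} and \ref{lem:two}}\label{app}

For $s<R$, let $\zeta_0$ solve $-\Delta\zeta_0=\varrho_{z,s}$ in $B(z,R)$ with zero boundary
values. This function is radial and nonincreasing, and it equals $\gamma(|x-z|,R)$ for
$|x-z|\ge s$. By scaling,
\begin{equation}\label{e:zeta}
\gamma(s,R)\le\zeta_0\le\gamma(s,R)+C\gamma(s,2s)\quad\hbox{on }\overline{B(z,s)} .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:one}}

Write $W=W_{z,s}$, and let $G$ be the Green operator of $B$. The function
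$\xi=G1=(R^2-|x-z|^2)/(2n)$ satisfies $M\xi\le1/2$. Hence the series
$\zeta=\sum_{l\ge0}(GV)^l\zeta_0$ converges uniformly, and
$$
-\Delta\zeta=V\zeta+\varrho_{z,s},\qquad\zeta\ge\zeta_0\ \hbox{ in }B,\qquad
\zeta=0\ \hbox{ on }\partial B .
$$
Testing with $\xi$ gives $\int\zeta\le\frac12\int\zeta+R^2/(2n)$, so $\int\zeta\le R^2/n$. The
boundary flux $\omega=-\partial_\nu\zeta$ satisfies
\begin{equation}\label{e:flux}
\omega\ge-\partial_\nu\zeta_0=\frac1{|\partial B|},\qquad
\int_{\partial B}\Big(\omega-\frac1{|\partial B|}\Big)=\int_BV\zeta\le\frac{MR^2}n .
\end{equation}
Green's formula for $u$ and $\zeta$ reads
$$
\int_{\partial B}u\,\omega+\int_B\zeta Wu^+=\int_B\varrho_{z,s}u-\int_B\zeta g .
$$
On the support of $W$ we have $\zeta\ge\gamma(s,R)\ge\gamma(s,2s)$. Therefore
$\varrho_{z,s}u\le\frac12\zeta Wu^+$, and so
$$
\int_{\partial B}u\,\omega+\frac{\gamma(s,R)}2\int_BWu^+\le\frac{R^2}n\|g\|_\infty .
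$$
Together with (\ref{e:flux}), this proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:two}}

{\bf Step 1} ({\it Definition of $m_\pm$}).
Put $\varrho_\pm=\varrho_{z_\pm,s_\pm}$, and define $\varphi,\Phi\in X$ by
$$
-\Delta\varphi=\varrho_+-\varrho_-,\qquad-\Delta\Phi=\varrho_++\varrho_- .
$$
Fix $R$ such that the balls $\overline{B(z_\pm,R)}$ are disjoint and contained in $\Omega$. The
Green function of $\Omega$ is bounded away from the diagonal. So in $B(z_\pm,R)$ both $\Phi$ and
$\pm\varphi$ differ from the corresponding $\zeta_0$ by a function which stays bounded as
$s_+,s_-\to0$. By (\ref{e:cap}) and (\ref{e:zeta}), for small radii we have on $B_\pm$
\begin{equation}\label{e:phi}
\pm\varphi\ge\gamma(s_\pm,2s_\pm),\qquad|\varphi|=(1-o(1))\Phi,\qquad
\max_{B_\pm}\Phi\le C\min_{B_\pm}\Phi .
\end{equation}
Put $m_\pm=\varrho_\pm/|\varphi|$ on $B_\pm$ and $m_\pm=0$ elsewhere, and let $m=m_++m_-$. Then
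$m_\pm\le W_\pm/2\le Cs_\pm^{-2}$ and $-\Delta\varphi=m\varphi$.

\medskip\noindent
{\bf Step 2} ({\it The eigenvalues of $-\Delta\psi=\mu m\psi$ satisfy $\mu_1<\mu_2=1<\mu_3$}).
Since $\Phi>0$ and $-\Delta\Phi=m|\varphi|$, the ground state substitution gives, for
$\psi\in H^1_0(\Omega)$,
$$
\int_\Omega|\nabla\psi|^2\ge\int_\Omega\frac{|\varphi|}\Phi\,m\psi^2
+\int_{B_+\cup B_-}\Phi^2\,|\nabla(\psi/\Phi)|^2 .
$$
Suppose that $\psi/\Phi$ has mean zero on $B_+$ and on $B_-$. By the Poincar\'e inequality and
(\ref{e:phi}), the last integral is then at least
$c\sum_\pm s_\pm^{-2}\int_{B_\pm}\psi^2\ge c'\int m\psi^2$, with $c'>0$ independent of the radii.
So for small radii $\int|\nabla\psi|^2\ge(1+c'/2)\int m\psi^2$ on a subspace of codimension two.
Hence $\mu_3>1$. The eigenfunction $\varphi$ has eigenvalue $1$ and changes sign, so
$\mu_1<\mu_2=1$.

\medskip\noindent
{\bf Step 3} ({\it Proof of (i)}).
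Let $a,b$ be supported in $B_+,B_-$ respectively, and let $\cL_{a,b}u=0$. Testing with $\varphi$
gives
\begin{equation}\label{e:test}
\int_\Omega\Big[(a|\varphi|-\varrho_+)u^++\varrho_+u^-
+(b|\varphi|-\varrho_-)u^-+\varrho_-u^+\Big]=0 .
\end{equation}
Under the assumptions of (i), $a|\varphi|\ge\alpha\varrho_+$ and $b|\varphi|\ge\alpha\varrho_-$.
So $u=0$ wherever $\varrho_++\varrho_->0$. Elsewhere $a=b=0$. Thus $u$ is harmonic in $\Omega$,
and $u=0$.

\medskip\noindent
{\bf Step 4} ({\it Proof of (ii)}).
Let $-\Delta v=t(m_+v^+-m_-v^-)$ with $\|v\|_\infty=1$ and $0\le t\le3/2$. Then $t>0$, and
$t\le1$ by (i).

If $v\ge0$, then $v>0$ in $\Omega$ and $m_v=m_+$. So $(t,v)$ is the normalized principal
eigenpair for the weight $m_+$, and this eigenvalue is simple. If $v\le0$, the same holds for
$(t,-v)$ and the weight $m_-$.

Suppose that $v$ changes sign. Testing with $v^\pm$ shows that
$\int|\nabla\psi|^2\le t\int m\psi^2$ on the two-dimensional span of $v^+$ and $v^-$. Hence
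$t\ge\mu_2=1$, and so $t=1$. Now (\ref{e:test}) gives $\varrho_+v^-=\varrho_-v^+=0$, whence
$-\Delta v=mv$. By Step 2, $v$ is a multiple of $\varphi$, and the factor is positive because
$\varrho_+v^-=0$. So $v=\varphi/\|\varphi\|_\infty$ and $m_v=m$, and $v$ spans the kernel of
$-\Delta-m$. By (\ref{e:phi}), $v$ has no zero in $B_+\cup B_-$. \qed

\end{document}
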